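\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rk}{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Piv}{\mathrm{Piv}}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Critical percolation on rapidly mixing transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
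We study bond percolation on an arbitrary finite transitive graph with $V$ vertices, of any degree. We prove that if the relaxation time $\trel$ of the random walk is $\exp(o(\sqrt{\log V}))$, then the rescaled cluster sizes in the critical window have the same limit as in the Erd\H{o}s--R\'enyi random graph. Nothing is assumed about the local geometry, and the theorem covers graphs on which the triangle condition is false.

For every finite transitive graph we also determine the size of the largest cluster below, inside and above the window, up to a fixed power of $\trel\log V$. Thus the Erd\H{o}s--R\'enyi exponents hold whenever $\trel=V^{o(1)}$. Both results rest on a new inequality for two-arm events, valid for every $p$ on every finite transitive graph.
\end{abstract}
\maketitle

\section{Introduction \& main results}

Let $G$ be a finite vertex-transitive graph, always assumed simple and connected, with vertex set $\Vcal$, volume $V=|\Vcal|$ and degree $m$. In \emph{bond percolation} each edge is declared open with probability $p$, independently of the others. The components of the open subgraph are called \emph{clusters}, and $\Ccal_j$ denotes the $j$th largest one.

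When $G$ is complete this is the Erd\H{o}s--R\'enyi random graph (ERRG), whose phase transition has three regimes \cite{Bol84,Luc90,Ald97}. Let $V^{-1/3}\ll\vep\ll1$.
\begin{itemize}
\item \emph{Below the window:} at $p=(1-\vep)/V$ we have $|\Ccal_1|\sim2\vep^{-2}\log(\vep^3V)$ in probability.
\item \emph{Inside the window:} at $p=(1+\lambda V^{-1/3})/V$ the sequence $V^{-2/3}(|\Ccal_1|,|\Ccal_2|,\dots)$ converges in distribution to $\mathbf Z_\lambda$. This is the decreasing sequence of excursion lengths of $W_s+\lambda s-s^2/2$ above its running minimum, where $W$ is a Brownian motion.
\item \emph{Above the window:} at $p=(1+\vep)/V$ we have $|\Ccal_1|\sim2\vep V$ and $|\Ccal_2|=o(\vep V)$ in probability.
\end{itemize}

This picture is expected to be universal among high-dimensional graphs. The hypercube has served as the test case, and Hulshof and Nachmias \cite{HulNac20} give the search for more general arguments as the reason for studying it. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS1} showed that a finite \emph{triangle condition} implies that critical clusters have size of order $V^{2/3}$. The same condition gives the order of $|\Ccal_1|$ below the window \cite{HulNac20}. It was verified for the hypercube and for high-dimensional tori in \cite{BCHSS2}, and expanders of large girth were treated in \cite{Nac09}. Van der Hofstad and Nachmias \cite{HofNac17} found the size of the giant under three hypotheses: diverging degree, a small triangle diagram for the non-backtracking walk, and a precise a priori estimate of the critical point. Under essentially the same hypotheses Blanc-Renaudie, Broutin and Nachmias \cite{BBN} proved convergence to $\mathbf Z_\lambda$. See \cite{BN} for high-dimensional tori.

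All these results need an input that has been obtained only with the help of a large parameter, such as the degree or the girth. For \emph{infinite} graphs, the triangle condition was recently proved assuming nonamenability alone \cite{OAI}. That argument uses a spectral gap of constant size.

In this paper the only hypothesis is a weak bound on the spectral gap. Let $D$ be the transition matrix of simple random walk on $G$, let $P=(I+D)/2$, and let $1-1/\trel$ be the second largest eigenvalue of $P$. Throughout,
\[
L:=\text{the least power of $2$ that is at least }\trel\log(10V).
\]

\subsection{The scaling limit in the critical window}
Our main result is the following.

\begin{theorem}\label{thm:limit}
Consider any sequence of finite transitive graphs with $V\to\infty$ and
\begin{equation}\label{e:hyp}
\log\trel=o\big(\sqrt{\log V}\big).
\end{equation}
There are numbers $p_*\in(0,1)$ and $a,b\in[L^{-C},L^C]$, depending on the graph, such that for every $\lambda\in\mathbb R$, percolation with $p=p_*(1+b\lambda V^{-1/3})$ satisfies
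\[
\frac{1}{aV^{2/3}}\big(|\Ccal_1|,|\Ccal_2|,\dots\big)\stackrel{\mathrm d}{\longrightarrow}\mathbf Z_\lambda\qquad\text{in }\ell^2 .
\]
Here $C$ is an absolute constant, so that $a$ and $b$ are $V^{o(1)}$.
\end{theorem}

Every transitive graph has $\trel\le4m\operatorname{diam}(G)^2$, see \cite[Chapter 13]{LP}. So for bounded degree, \eqref{e:hyp} holds as soon as the diameter is $\exp(o(\sqrt{\log V}))$. This covers the cube-connected cycles and the lamplighter graphs over a cycle. By \cite{HS} it also covers \emph{every} bounded-degree Cayley graph of a symmetric or alternating group. Examples of unbounded degree are the hypercube, all Hamming graphs, the permutahedron, and the tori $\mathbb Z_n^d$ with $d\gg\log n$. Transitive expanders satisfy \eqref{e:hyp} with room to spare.

\begin{rk}
The triangle diagram $\sum_{u,v}\P(x\conn u)\P(u\conn v)\P(v\conn x)$ need not be bounded under \eqref{e:hyp}. Take the Cartesian product of a complete graph on $r\to\infty$ vertices with a $3$-regular transitive expander on at least $\exp(\log^3r)$ vertices, so that $\trel=O(r)$. Let $\chi_r$ be the expected cluster size within one clique. If $3p\chi_r\le1/2$, then the expected cluster size in the product is at most $2r$. Hence $p\chi_r>1/6$ in the critical window. This forces $\chi_r\ge cr$, and the triangle diagram is at least of order $r^2$.
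\end{rk}

\subsection{The maximal volume of clusters in the three regimes}
Our second result is less precise but has no hypothesis at all. Write $K_x$ for the cluster of $x$ and $\chi(p)=\E_p|K_x|$. As in \cite{BCHSS1}, define $p_c$ by
\[
\chi(p_c)=\tfrac12V^{1/3}.
\]

\begin{theorem}\label{thm:exponents}
There is an absolute constant $C$ with the following property. Consider any sequence of finite transitive graphs with $V\to\infty$ and any sequence $\vep\in[0,1]$, and put $\bar\vep=\vep+V^{-1/3}$. Then, with high probability:
\begin{enumerate}
\item[(a)] if $p=p_c(1-\vep)$, then $L^{-C}\bar\vep^{\,-2}\le|\Ccal_1|\le L^C\bar\vep^{\,-2}$;
\item[(b)] if $p=p_c(1+\vep)<1$, then $L^{-C}\bar\vep V\le|\Ccal_1|\le L^C\bar\vep V$ and $|\Ccal_2|\le L^C(\bar\vep^{\,3}V)^{-1/4}|\Ccal_1|$.
\end{enumerate}
\end{theorem}

In particular, if $\trel=V^{o(1)}$, then critical clusters have size $V^{2/3+o(1)}$, the window has relative width $V^{-1/3+o(1)}$, and a unique giant emerges above it. This applies to all bounded-degree transitive graphs of diameter $V^{o(1)}$.

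\begin{rk}
We do not expect \eqref{e:hyp} to be optimal. The six-dimensional torus suggests that $\trel\le V^{1/3-\delta}$ should be enough for Theorem~\ref{thm:limit}, and we cannot prove this. We also do not address the exact constants far from the window, or the metric structure of the clusters.
\end{rk}

\subsection{About the proofs}
The derivative of $\chi$ measures how likely the two ends of an edge are to lie in distinct large clusters. For two \emph{distant} points this is easy to bound from below. The difficulty is to bring the points together, since the usual finite-energy surgery has a cost exponential in their distance. Theorem~\ref{thm:ultra} below makes the cost polynomial, and Theorem~\ref{thm:exponents} follows quickly.

Theorem~\ref{thm:limit} requires us to remove the errors $L^C$. We first show that a percolation path spreads out like a random walk: multiplying its length by $L^C$ doubles the number of random walk steps that it can simulate. After $\log_2L$ doublings its endpoint is roughly uniform. The total length is $L^{C\log L}$, which is the source of \eqref{e:hyp}. It follows that the number of edges between two large clusters is proportional to the product of their sizes, up to a factor $V^{o(1)}$. Much larger clusters then mix these pieces in proportions given by a Perron eigenvector, and for them the factor improves to $1+o(1)$ with a polynomial rate. The last step, sprinkling into the window and applying a criterion of Aldous, follows the plan of \cite{BBN}.

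Our use of depth-first search comes from Gladkov's proof of his three-point inequality \cite{Gla}, where a random search order with the symmetry that we need is also noted. The counting of pivotal segments in Section~\ref{sec:mix} is in the spirit of Kesten's pattern theorem \cite{Kes63} and is related to the corridors of \cite{OAI}. The exploration martingales of Section~\ref{sec:limit} go back to \cite{AKN}.

\subsection{A general inequality}
Define the \emph{two-arm function}
\[
A(x,y):=\E_p\big[|K_x|\,|K_y|\,;\ x\nconn y\big].
\]

\begin{theorem}\label{thm:ultra}
For every finite transitive graph, every $p\in(0,1)$ and all vertices $x,y,z$,
\[
A(x,z)\le2^{10}\max\{A(x,y),A(y,z)\}.
\]
\end{theorem}

On $\mathbb Z^d$, Cerf \cite{Cerf} compared two-arm events at a polynomial cost whose exponent grows with $d$. For us it is essential that the constant does not depend on the graph.

\subsection{The structure of this paper}
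Section~\ref{sec:prelim} collects known tools. Theorem~\ref{thm:ultra} is proved in Section~\ref{sec:ultra} and Theorem~\ref{thm:exponents} in Section~\ref{sec:sizes}. Section~\ref{sec:mix} shows that percolation paths mix, and Section~\ref{sec:limit} deduces Theorem~\ref{thm:limit}.

\section{Preliminaries}\label{sec:prelim}

We always take $V$ large. We write $X\lesssim Y$ if $X\le L^CY$ for an absolute constant $C$, and $X\approx Y$ if also $Y\lesssim X$. Powers of $\log V$ are absorbed by this notation. An event holds \emph{whp} if its probability tends to $1$, and \emph{wop} (with overwhelming probability) if it fails with probability smaller than every power of $1/V$. We write $\pm\delta$ for a quantity of modulus at most $\delta$, and $\phi(W)=\sum_{x\in W}\phi(x)$ for a function $\phi$ on vertices.

Fix a vertex $o$. Let $d(x,y)\in[0,\infty]$ be the length of a shortest open path, and put
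\[
T(x,y)=\P(x\conn y),\qquad T_n(x,y)=\P(d(x,y)\le n).
\]
A superscript $S\subset\Vcal$ refers to percolation on $G\setminus S$: edges touching $S$ are closed, and the vertices of $S$ have empty clusters. Thus $\chi^S(x)=\E^S|K_x|\le\chi$. Given that $S$ is a cluster, the rest of the configuration has law $\P^S$. We use this without comment.

The following are standard consequences of Russo's formula, the BK inequality and the tree-graph inequalities of Aizenman and Newman \cite{AN}:
\begin{gather}
\chi'(p)=\frac m{1-p}\sum_yD(o,y)A(o,y)\le m\chi^2,\label{e:russo}\\
\E|K_o|^2\le\chi^3,\qquad\sum_y\E\big[(1+d(o,y))^j;\,o\conn y\big]\le j\chi^{j+1}\quad(j=1,2),\label{e:tree}\\
\sum_{x,y}\big(T(x,y)-T^S(x,y)\big)\le|S|\chi^2.\label{e:through}
\end{gather}
Moreover $\P(|K_o|\ge k)\le\sqrt{e/k}\,e^{-k/(2\chi^2)}$ for $k\ge\chi^2$ by \cite[Proposition 5.1]{AN}, so that
\begin{equation}\label{e:max}
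|\Ccal_1|\le\chi^2\log^2V\qquad\text{wop.}
\end{equation}
Clearly $A(x,y)\le\chi^2$. By \eqref{e:tree} and \eqref{e:through}, the average of $A$ satisfies
\begin{equation}\label{e:Abar}
\bar A:=\frac1V\sum_yA(o,y)=\frac1V\E\Big[|K_o|\sum_y\chi^{K_o}(y)\Big]\ge\chi^2-\frac{\chi^5}V .
\end{equation}

The next three lemmas hold on any finite graph, with arbitrary edge probabilities $p_e$.

\begin{lemma}[van den Berg, H\"aggstr\"om and Kahn \cite{BHK}]\label{lem:BHK}
Conditionally on $y\nconn v$, any two decreasing functions of $K_y$ are positively correlated.
\end{lemma}

\begin{lemma}[Gladkov \cite{Gla}]\label{lem:DTBK}
Let an algorithm test edges of a configuration $\omega_1$ one at a time, adaptively. Let $\omega_2$ agree with $\omega_1$ on the tested edges and be resampled elsewhere. The probability that there are an $\omega_1$-open path from $x$ to $a$ and an $\omega_2$-open path from $y$ to $b$ sharing no tested edge is at most $T(x,a)T(y,b)$.
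\end{lemma}
\begin{proof}
Stop the algorithm after $t$ tests. We check that the probability is non-increasing in $t$. Fix the first $t$ outcomes and, in both configurations, all edges but the next tested edge $e$. If the event for $t+1$ holds with $e$ closed, then the event for $t$ surely holds. If it holds only with $e$ open, then just one of the paths uses $e$, so the event for $t$ has probability at least $p_e$.
\end{proof}

\begin{lemma}[Hutchcroft {\cite[Theorem 2.2]{Hut21}}]\label{lem:tight}
Let $k_*=\min\{k:\P(|\Ccal_1|\ge k)\le1/e\}$. There are absolute constants $c,C>0$ such that for all $s\ge1$,
\[
\P(|\Ccal_1|\ge sk_*)\le Ce^{-cs}\qquad\text{and}\qquad\P(|\Ccal_1|<k_*/s)\le C/s.
\]
\end{lemma}

\begin{lemma}[Aldous {\cite[Proposition 4]{Ald97}}]\label{lem:aldous}
Given finitely many weights $x_i>0$ and $q>0$, join $i$ and $j$ independently with probability $1-e^{-qx_ix_j}$. Suppose that, along a sequence,
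\[
\frac{\sum x_i^3}{(\sum x_i^2)^3}\to1,\qquad q-\frac1{\sum x_i^2}\to\lambda,\qquad\frac{\max x_i}{\sum x_i^2}\to0 .
\]
Then the decreasing sequence of component weights converges in distribution to $\mathbf Z_\lambda$ in $\ell^2$.
\end{lemma}

Finally, let $X_1,X_2,\ldots\in[0,B]$ be a finite adapted sequence, and let $\bar X_i$ be the conditional mean of $X_i$ given the past. For $\delta\in(0,1]$ we have
\begin{equation}\label{e:mart}
\Big|\sum X_i-\sum\bar X_i\Big|\le\delta\sum\bar X_i+\frac{B\log^2V}\delta\qquad\text{wop.}
\end{equation}
Indeed $e^x\le1+x+x^2$ for $|x|\le1$, so for either sign $\sigma$ the exponential of $\frac\delta B\sum(\sigma X_i-\sigma\bar X_i-\delta\bar X_i)$ has mean at most $1$.

\section{The two-arm function: proof of Theorem \ref{thm:ultra}}\label{sec:ultra}

\subsection{Blocking implies comparability}
Fix $S\subset\Vcal$ and $x,y\notin S$. Write $K'_v$ for the cluster of $v$ in $G\setminus S$. For $Y\subset\Vcal\setminus S$, let $f(Y)$ be the expected number of vertices connected to $Y$ in $G$, counting $Y$ itself, when all edges from $Y$ to $\Vcal\setminus(S\cup Y)$ are closed. Thus $f(K_v')=\E[|K_v|\mid K'_v]$ has mean $\chi$. The next lemma says that if the clusters of $x$ and $y$ often obstruct each other, then $\chi^S(y)$ cannot be much smaller than $\chi^S(x)$.

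\begin{lemma}\label{lem:block}
We have
\[
\Theta(S):=\chi\,\chi^S(x)-\E\big[|K_x'|\,f(K_y')\,;\,K_x'\ne K_y'\big]\le5\chi\sqrt{\chi^S(x)\chi^S(y)} .
\]
\end{lemma}

\begin{proof}
We may assume $x\neq y$. We first modify the graph so that all degrees are at most $3$. Replace each vertex by a path of edges of probability $1$, and attach its original edges to distinct vertices of that path. At a further vertex of the path attach, again with probability $1$, a \emph{counted leaf}. From now on $|\cdot|$ is the number of counted leaves in a set. Attach one more leaf to each of the paths replacing $x$ and $y$, and rename these leaves $x$ and $y$. None of the quantities in the lemma changes. Let $p_e$ be the probability of the edge $e$.

Explore $K_y'$ by depth-first search in $G\setminus S$, testing only edges that lead to undiscovered vertices. At each vertex of degree $3$, an independent fair coin decides the order of the two edges other than the edge of arrival. The coins are held fixed except in Step~3. When $e$ is about to be tested, let $g(e)\ge0$ be the conditional expectation of $|K_y|$ with $e$ set open, minus the same with $e$ set closed. Here $K_y$ is the cluster in the whole graph.

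Let $\Piv$ be the set of open pivotal edges for $\{y\conn x\text{ in }G\setminus S\}$, ordered from $y$ to $x$. All of them are tested. For $e\in\Piv$, let $K^e$ be the part of $K_x'$ that is separated from $y$ by $e$. Put
\[
\Gamma=\sum_{e\in\Piv}(1-p_e)g(e).
\]

\emph{Step 1: an identity.} For every function $\varphi$ of sets,
\begin{equation}\label{e:identity}
\E\big[\varphi(K'_x)\big(\chi-f(K'_y)\big);\,K'_x\ne K'_y\big]=\E\sum_{e\in\Piv}(1-p_e)g(e)\varphi(K^e).
\end{equation}
To see this, note that the conditional expectation of $|K_y|$ moves from $\chi$ to $f(K'_y)$ during the search. Given $K'_x=W\not\ni y$, its increments have mean zero, except that it drops by $p_eg(e)$ whenever an edge $e$ leading into $W$ is tested. So the left side is the mean of $\varphi(K_x')\sum p_eg(e)$ on the event $K_x'\ne K_y'$, where the sum is over the edges between these two clusters. Opening such an edge makes it pivotal, does not alter the search before its test, and multiplies the probability by $p_e/(1-p_e)$. This gives \eqref{e:identity}.

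Let $\Theta'$ be the value of \eqref{e:identity} for $\varphi=|\cdot|$. Then $\Theta(S)-\Theta'=\chi\,\E[|K'_x|;K'_x=K'_y]$ is at most $\chi\min\{\chi^S(x),\chi^S(y)\}$. It remains to show that $\Theta'\le4\chi\sqrt{\chi^S(x)\chi^S(y)}$.

\smallskip
\emph{Step 2: $\E\Gamma^2\le2\chi^2$.} Stop the search just after it finds an edge $e$ open and discovers its endpoint $v$. Let $Y$ and $C$ be the clusters of $y$ and $v$ in $G\setminus S$ with $e$ deleted. Let $\tilde\P$ be the conditional law given the history and the event $v\notin Y$. Under $\tilde\P$ the search next explores exactly $C$. Put $X=\one_{\{x\in C\}}$, which is the indicator of $e\in\Piv$, and let $\Phi$ be the size of the cluster of $v$ in $G\setminus Y$. We claim that
\begin{equation}\label{e:step2}
\tilde\E\Big[X\Big(g(e)+\sum_{e'\in\Piv\text{ after }e}(1-p_{e'})g(e')\Big)\Big]\le\tilde\E[X\Phi]\le\tilde\E[Xf(C)].
\end{equation}
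The second inequality follows by conditioning on $Y$ and $C$. Also $\tilde\E\Phi\ge g(e)$. Indeed, with $e$ deleted, $g(e)$ is the conditional mean of $|K_v|\one_{\{y\notin K_v\}}$, and when $y\notin K_v$ we have $v\notin Y$ and $\Phi=|K_v|$. So it suffices to bound the sum over $e'$ by the covariance of $X$ and $\Phi$.

This covariance is the expected sum, over the tests $e'$ made while exploring $C$, of $\tilde p(1-\tilde p)\Delta X\,\Delta\Phi$. Here $\tilde p$ is the conditional $\tilde\P$-probability that $e'$ is open, and $\Delta$ denotes the difference between the conditional $\tilde\P$-expectations given $e'$ open and given $e'$ closed. Since $\{v\notin Y\}$ is decreasing, $\tilde p\le p_{e'}$. Tests with $\tilde p\in\{0,1\}$ contribute nothing to either side.

Let $v'$ be the undiscovered endpoint of $e'$. Let $\P^0$ be the product measure given the history before the test of $e'$, with $e$ and $e'$ deleted. In terms of $\P^0$, the conditioning is $\{v\notin Y\}$ if $e'$ is closed and $\{v,v'\notin Y\}$ if $e'$ is open. Under $\P^0$, the conditional expectations of $X$ and of $\Phi$ given $Y$ are decreasing in $Y$. By Lemma~\ref{lem:BHK}, adding the condition $v'\notin Y$ can only increase their means. Therefore
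\begin{align*}
\Delta X&\ge\P^0\big(v'\conn x\text{ and }v'\nconn v\text{ in }G\setminus S\ \big|\ v,v'\notin Y\big),\\
\Delta\Phi&\ge\E^0\big[|K_{v'}|\one_{\{y,v\notin K_{v'}\}}\ \big|\ v,v'\notin Y\big].
\end{align*}
The first right side is the conditional probability that $e'\in\Piv$, given that $e'$ is open. For the second, condition on $K_{v'}=W$ with $y,v\notin W$. Then $v'\notin Y$, and $v\notin Y$ has conditional probability at least $\P^0(v\notin Y)\ge\P^0(v,v'\notin Y)$. Hence
\[
\Delta\Phi\ge\E^0\big[|K_{v'}|\one_{\{y,v\notin K_{v'}\}}\big]=g(e').
\]
This proves \eqref{e:step2}. Multiply it by $(1-p_e)g(e)$, average, and sum over $e$. Using \eqref{e:identity} with $\varphi=f$, we get
\[
\E\Gamma^2\le2\,\E\sum_{e\in\Piv}(1-p_e)g(e)f(K^e)\le2\chi\,\E f(K'_x)=2\chi^2 .
\]

\emph{Step 3: symmetry.} We have $\Theta'=\sum_a\E\Gamma_a$, where $a$ runs over the counted leaves and $\Gamma_a$ is the part of $\Gamma$ that comes from edges with $a\in K^e$. Suppose that $x,a\in K'_y$, and let $u$ be their last common ancestor in the search tree. As $x$ and $a$ are leaves, $u$ has two children. Their subtrees are distinct components of the open graph on the vertices of $G\setminus S$ that are still undiscovered once $u$ is found. Flipping the coin at $u$ exchanges the order in which these components are explored, and hence the order in which $x$ and $a$ are found. It changes neither $u$ nor $\Gamma_a$, because the edges contributing to $\Gamma_a$ are tested before the search leaves $u$. This flip is a measure-preserving involution, so exactly half of $\E\Gamma_a$ comes from the event that $x$ is found before $a$.

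Let $\Fcal$ be the history up to the discovery of $x$. Let $N$ be the number of counted leaves of $K_y'$ found later, with $N=0$ if $x$ is never found. We have shown that $\Theta'\le2\E[\Gamma N]$. Given $\Fcal$, the variable $\Gamma$ is decreasing in the untested edges and $N$ is increasing. With $H=\E[N\mid\Fcal]$, the Harris and Cauchy--Schwarz inequalities give
\[
\Theta'\le2\E[\Gamma H]\le2\sqrt{2\chi^2\,\E H^2}.
\]

\emph{Step 4: $\E H^2\le2\chi^S(x)\chi^S(y)$.} Complete $\Fcal$ to two conditionally independent configurations $\omega_1,\omega_2$. Then $\E H^2$ is the expected number of pairs $(a,b)$ such that $a$ is counted by $N(\omega_1)$ and $b$ by $N(\omega_2)$. When $x$ is found, all edges from a discovered vertex to an undiscovered one have been tested closed, except at the vertices of the tree path from $y$ to $x$. So $a$ and $b$ are joined to this path by untested edges. If $a$ attaches no later than $b$, then $y\conn a$ in $\omega_1$ and $x\conn b$ in $\omega_2$ by paths sharing no tested edge. Otherwise the same holds with $x$ and $y$ exchanged. Now apply Lemma~\ref{lem:DTBK} in $G\setminus S$ and sum over $a$ and $b$.
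\end{proof}

\subsection{Proof of Theorem \ref{thm:ultra}}
We may assume that $x,y,z$ are distinct. Write $A=A(x,z)$ and $\max\{A(x,y),A(y,z)\}=rA$.

Explore $K_y$ in $G$ by testing edges from discovered to undiscovered vertices, according to any fixed rule. Let $F_t$ be the $\P$-expectation of $|K_y|$ given the first $t$ tests, viewed as a function of their outcomes. Let $g_t$ be the difference between the two possible values of $F_t$. For $W\not\ni y$, let $R^W_t$ be the sum of $pg_s$ over those $s\le t$ for which the $s$th edge leads into $W$. The process $R^W$ is predictable, and $F_t+R^W_t$ is a $\P^W$-martingale with mean $\chi$. We use the index $\infty$ for terminal values.

Let $\mathcal D$ be the event that $x,y,z$ lie in three distinct clusters. For $v\in\{x,z\}$ put
\[
I_v=\E\big[|K_x||K_z|\big(|K_y|+R^{K_v}_\infty\big);\,\mathcal D\big].
\]
Conditioning on $K_x$ and $K_z$ and taking $W=K_x\cup K_z$ gives
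\begin{equation}\label{e:Isum}
I_x+I_z=\chi\,\E\big[|K_x||K_z|;\mathcal D\big]+\E\big[|K_x||K_y||K_z|;\mathcal D\big]\le\chi A(1+r).
\end{equation}

To bound $I_z$ from below, condition on $K_z=S$ with $x,y\notin S$. Let $N_t$ and $\hat F_t$ be the $\P^S$-expectations of $|K_x|\one_{\{x\nconn y\}}$ and of $f(K_y)$ given the first $t$ tests. Put $n=\chi^S(x)$, so that $N_t\le n$. We have $\hat F_t\ge F_t$, since $\hat F_t$ ignores the information that some edges into $S$ are closed. An open test increases $\hat F$ and decreases $N$. So $\hat F_t(n-N_t)$ is a nonnegative submartingale, and its terminal mean is $\Theta(S)$.

For $0<s<n$, let $\sigma$ be the first time that $N_t\le s$, or $\infty$ if there is none. Optional stopping gives
\[
\E^S\big[F_\infty\one_{\{\sigma=\infty\}}+R^S_\sigma\big]=\chi-\E^S[F_\sigma;\,\sigma<\infty]\ge\chi-\frac{\Theta(S)}{n-s}.
\]
Integrating over $0<s<(1-e^{-2})n$, we obtain
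\begin{align*}
\E^S\big[|K_x|\one_{\{x\nconn y\}}(|K_y|+R^S_\infty)\big]&=\E^S\Big[N_\infty F_\infty+\sum_tN_{t-1}(R^S_t-R^S_{t-1})\Big]\\
&\ge(1-e^{-2})\chi\,\chi^S(x)-2\Theta(S).
\end{align*}
Multiply by $|S|$ and average over $S=K_z$. The restriction $y\notin K_z$ removes at most $A(x,y)$ from $A=\E[|K_z|\chi^{K_z}(x)]$. By Lemma~\ref{lem:block} and Cauchy--Schwarz, the average of $|S|\Theta(S)$ is at most $5\chi\sqrt{A(x,z)A(y,z)}$. Hence
\[
I_z\ge\chi A\big((1-e^{-2})(1-r)-10\sqrt r\big),
\]
and the same holds for $I_x$. If $r\le2^{-10}$, then $I_x+I_z\ge1.1\,\chi A$, contradicting \eqref{e:Isum}.\qed

\section{Cluster sizes: proof of Theorem \ref{thm:exponents}}\label{sec:sizes}

\begin{lemma}\label{lem:apriori}
On every finite transitive graph the following hold.
\begin{enumerate}
\item[(a)] $(1-p)\chi'(p)\ge mL^{-11}\bar A$ for all $p\in(0,1)$.
\item[(b)] $mp_c\approx1$, $1-p_c\approx1$, and $\chi(p_c(1-\vep))\approx1/\bar\vep$ for $\vep\in[0,1]$.
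\item[(c)] $\P_p(|K_o|\ge k)\lesssim\vep+k^{-1/2}$ for $\vep\geq0$ and $p\le p_c(1+\vep)$. In particular $\E_p[|K_o|\wedge k]\lesssim\sqrt k$ for $p\le p_c$.
\item[(d)] For $p\le p_c$ and $r\ge1$ we have $\sum_yT_r(o,y)\lesssim r$ and $\P(r\le d(x,y)<\infty)\lesssim r^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $a(t)=\sum_yP^t(o,y)A(o,y)$. Theorem~\ref{thm:ultra}, applied to the positions of the walk at times $0,t,2t$, gives $a(2t)\le2^{11}a(t)$. Thus $a(L)\le L^{11}a(1)$. All entries of $P^L$ are at least $0.9/V$, and $2a(1)=(1-p)\chi'/m$ by \eqref{e:russo}.

(b) For $p\le p_c$, part (a), \eqref{e:russo} and \eqref{e:Abar} give $m/(2L^{11}(1-p))\le\chi'/\chi^2\le m$. This bounds $1-p_c$ from below, and the other claims follow by integration.

(c) We use the entropy method of \cite{DM,Hut22}. Explore $K_o$ edge by edge, making at most $m|K_o|$ tests. The relative entropy of the outcome under $\P_q$ with respect to $\P_p$ is at most $m\chi(q)(p-q)^2/(p(1-p))$. Relative entropy dominates the squared Hellinger distance, so
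\[
\sqrt{\P_p(|K_o|\ge k)}\le\sqrt{\frac{\chi(q)}k}+\sqrt{\frac{m\chi(q)(p-q)^2}{p(1-p)}} .
\]
Let $\delta=\vep+k^{-1/2}$. We may assume that $\delta\le(1-p_c)/2$, as otherwise the claim is trivial. Take $p=p_c(1+\vep)$ and $q=p_c(1-\delta)$, and use (b).

(d) Deleting each open edge with probability $1/(2r)$ preserves a given path of length at most $r$ with probability at least $1/2$. So the first bound follows from (b).

For the second we follow Kozma and Nachmias \cite{KN}. Let $\psi(r)$ be the largest probability, over all $S$ and $x$, that some vertex lies at intrinsic distance $r$ from $x$ in $G\setminus S$. If $|K_x|<k$, then some level between $r$ and $2r$ has at most $k/r$ vertices. Conditioning on the ball up to the first such level gives
\[
\psi(3r)\le Bk^{-1/2}+(k/r)\psi(r)^2,
\]
where $1\le B\lesssim1$ comes from (c). Put $B'=216B^2$. Choosing $k=r^2/(6B')$ shows by induction that $\psi(r)\le B'/r$ when $r$ is a power of $3$. Finally, if $2r<d(x,y)<\infty$, then the intrinsic balls of radius $r$ around $x$ and $y$ are disjoint. Conditioning on the first shows that this has probability at most $\psi(r)^2$.
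\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponents}]
By Lemma~\ref{lem:tight}, $|\Ccal_1|\approx k_*$ whp and $|\Ccal_1|\le L^2k_*$ wop. Since $\P(|\Ccal_1|\ge k_*-1)>1/e$ and $k_*\geq 2$,
\begin{equation}\label{e:kstar}
k_*\lesssim V\,\P(|K_o|\ge k_*-1),\qquad k_*^2\lesssim V\chi,\qquad\chi\le1+\E[|K_o|\wedge L^2k_*].
\end{equation}

(a) By \eqref{e:max}, $k_*\lesssim\chi^2$. By \eqref{e:kstar} and Lemma~\ref{lem:apriori}(c), $\chi\lesssim\sqrt{k_*}$. Now use Lemma~\ref{lem:apriori}(b).

(b) By \eqref{e:kstar} and Lemma~\ref{lem:apriori}(c),
\begin{equation}\label{e:superupper}
k_*\lesssim\bar\vep V,\qquad\chi\lesssim\vep k_*+\sqrt{k_*}\lesssim\bar\vep^{\,2}V.
\end{equation}
So $k_*\gtrsim\bar\vep V$ will follow once we show that $\chi\gtrsim\bar\vep^{\,2}V$.

Consider any $p\ge p_c$ and put $k=L^2k_*\lesssim\sqrt{V\chi}$. If $k>V/2$, then $\chi\gtrsim V$ by \eqref{e:kstar}. Otherwise choose $q\le p$ with $\chi(q)=\min\{\chi(p),V/(2k)\}$. Since $\chi(p)^3\ge V/8$, we have $\chi(q)\gtrsim\sqrt{V/\chi(p)}$. For $|S|\le k$, monotonicity and \eqref{e:through} at $q$ give $\sum_y\chi^S(y)\ge V\chi(q)/2$. Hence $\bar A\ge(\chi(p)-1)\chi(q)/2\gtrsim\sqrt{V\chi(p)}$. By Lemma~\ref{lem:apriori}(a), $(\sqrt\chi)'\gtrsim m\sqrt V$. Integrating from $p_c$ proves the claim.

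It remains to bound $|\Ccal_2|$. Let $\xi$ be the sum of $\one_{\{e\text{ open}\}}-p$ over the edges tested while exploring $K_o$. Then $p(1-p)\chi'=\E[|K_o|\xi]$ and $\E\xi^2\le pm\chi$. By Lemma~\ref{lem:apriori}(a) and Cauchy--Schwarz, $\bar A\lesssim(\chi\,\E|K_o|^2)^{1/2}\lesssim\chi\sqrt{k_*}$. Therefore
\[
\E\big[|\Ccal_1|^2|\Ccal_2|^2\big]\le V^2\bar A\lesssim(\bar\vep V)^4(\bar\vep^{\,3}V)^{-1/2},
\]
and Markov's inequality completes the proof.
\end{proof}

\section{Percolation paths mix}\label{sec:mix}

A \emph{kernel} is a nonnegative matrix indexed by $\Vcal$ that is invariant under the automorphisms of $G$. All rows and columns of a kernel $Q$ have the same $\ell^r$ norm $\|Q\|_r$, and we call $\|Q\|:=\|Q\|_1$ its \emph{mass}. Inequalities, minima, positive parts and the product $\alpha\cdot Q$ are taken entrywise. Our goal in this section is the following.

\begin{proposition}\label{prop:mix}
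Assume \eqref{e:hyp}. There is $p_1<p_c$ with $\chi(p_1)=V^{o(1)}$ such that the two-point function $\tau$ at $p_1$ satisfies
\[
\tau\ge V^{-1-o(1)}\qquad\text{and}\qquad\frac{m(p_c-p_1)}{1-p_1}\,\tau\le N+V^{-1+o(1)},
\]
where $N$ is a kernel of mass at most $1/4$.
\end{proposition}

Throughout the section $p\le p_c$.

\subsection{A diagrammatic estimate}
For a kernel $\phi$ put $Y_\phi(w)=\sum_{x\in K_w}\phi(x,w)$.

\begin{lemma}\label{lem:Y}
If $\phi=QT$ for a kernel $Q$ of mass at most $1$, then $\E[|K_o|\,Y_\phi(o)^2]\lesssim\chi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:apriori}(d), the kernel $\P(2^j\le d(x,y)<2^{j+1})$ has mass $\lesssim2^j$ and entries $\lesssim4^{-j}$. So its $\ell^{3/2}$ norm is $\lesssim1$. Summing over $j\le\log_2V$ gives $\|\phi\|_{3/2}\le\|T\|_{3/2}\lesssim1$. Put $\Phi(u)=(T\phi)(u,o)$. By the inequalities of Young and H\"older, $\|T^2\|_3$, $\|\Phi\|_3$ and $\|T\Phi\|_\infty$ are all $\lesssim1$. The tree-graph inequality for four points gives
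\[
\E[|K_o|Y_\phi(o)^2]\le\chi\sum_uT^2(o,u)\Phi(u)^2+2\chi\sum_uT(o,u)\Phi(u)\,T\Phi(u),
\]
and both sums are $\lesssim1$ by H\"older's inequality.
\end{proof}

\subsection{Inserting a short path into a long one}
For $n,M\ge1$, call a kernel $Q$ \emph{$(n,M)$-short} if it is symmetric, $\|Q\|\le1$ and $Q\le(M/n)T_n$. This property is preserved when $p$ increases. Write $\{ax|yb\}$ for the event that $a\conn x$, $y\conn b$ and $x\nconn y$. For a symmetric kernel $\alpha$ with values in $\{0,1\}$, put
\[
J_\alpha(a,b)=\sum_{x,y}\alpha(a,x)Q(x,y)\alpha(y,b)\,\P(ax|yb).
\]
The next lemma replaces the virtual link $Q$ by an open path. Its point is that, once $\chi$ is large, the conclusion does not involve $M$.

\begin{lemma}\label{lem:surgery}
There is an absolute constant $C_0$ such that the following holds. Let $Q$ be $(n,M)$-short, let $\theta\in(0,1)$, and suppose that $\chi\ge n(LM/\theta)^{C_0}$. Then for all $\alpha$ and all $z>0$,
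\[
\|(J_\alpha-z\chi T)_+\|\le\theta\chi^2+\frac{\theta\chi^2+2\|\alpha\cdot(TQT)\|}z .
\]
\end{lemma}

\begin{proof}
Perturb the edge lengths slightly so that distinct paths have distinct lengths, and call shortest open paths \emph{geodesics}. Subpaths of geodesics are geodesics. Let $\pi(\gamma)$ be the probability that the path $\gamma$ is a geodesic. Given that $\gamma$ is open, this is a decreasing event in the other edges. For a path $\gamma$ of length at most $n$ from $x$ to $y$, put $Q(\gamma)=Q(x,y)\pi(\gamma)/T_n(x,y)$. These weights sum to $Q(x,y)$, and $Q(\gamma)\le(M/n)\pi(\gamma)$. Let $\Lambda\ge1$ be a parameter and put $\ell=n\Lambda$.

\smallskip
\emph{Step 1: discarding bad paths.} Suppose that $\{ax|yb\}$ occurs and let $\gamma$ be a path from $x$ to $y$. Let $v$ be its first vertex in $K_y$, let $u$ be the last vertex in $K_x$ before $v$, and let $\gamma'$ be the subpath from $u$ to $v$. Call $\gamma$ \emph{good} if
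\begin{equation}\label{e:good}
d(x,u)\le\ell,\qquad Y_T(u)\le\Lambda,\qquad d(y,v)\le\ell,\qquad Y_T(v)\le\Lambda.
\end{equation}
By the BK inequality, the paths from $x$ to $y$ through a given vertex $u$ have total weight at most $(M/n)T_n(x,u)T_n(u,y)$. Since $\|T_n\|\lesssim n$, the paths that are not good contribute to $\|J_\alpha\|$ at most
\begin{equation}\label{e:bad}
L^CM\chi\sum_uT_n(o,u)\,\E\big[|K_o|;\ u\in K_o,\text{ and }d(o,u)>\ell\text{ or }Y_T(u)>\Lambda\big].
\end{equation}
Given the geodesic from $o$ to $u$, the mean of $|K_o|$ is at most $(d(o,u)+1)\chi$ by Harris' inequality. So $\E[|K_o|;\,\ell<d(o,u)<\infty]\lesssim\chi/\ell$ by Lemma~\ref{lem:apriori}(d). By transitivity and Lemma~\ref{lem:Y},
\[
\sum_uT(o,u)\E\big[|K_o|;\,u\in K_o,\ Y_T(u)>\Lambda\big]=\E\big[|K_o|Y_T(o);\,Y_T(o)>\Lambda\big]\lesssim\chi/\Lambda.
\]
Thus \eqref{e:bad} is $\lesssim M\chi^2/\Lambda$. We fix $\Lambda\lesssim M/\theta$ so that it is at most $\theta\chi^2$.

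\smallskip
\emph{Step 2: links.} Consider a path $\gamma$ of length at most $n$ from some $x$ to some $y$, and a subpath $\gamma'$ from $u$ to $v$ with first edge $e$ and last edge $e'$, possibly equal. We call $(\gamma,\gamma')$ a \emph{link for $(a,b)$} in a configuration if
\begin{itemize}
\item $\gamma'$ is a geodesic, and $e,e'$ are bridges of the open graph; and
\item after $e$ and $e'$ are closed, $\{ax|yb\}$ occurs, $\gamma$ is good, and $\gamma'$ is the subpath defined in Step~1.
\end{itemize}
The \emph{sides} of the link are the clusters $U$ of $a$ and $W$ of $b$, regarded as graphs, after $e$ and $e'$ are closed. Its \emph{weight} is $Q(\gamma)/\rho$, where
\[
\rho=\Big(\frac p{1-p}\Big)^{|\{e,e'\}|}\pi^{U\cup W}\big(\gamma'\setminus\{e,e'\}\big),
\]
and the last factor is $1$ if no edges remain. Note that $\rho\ge\pi(\gamma')$ and that $\rho$ is increasing in $U\cup W$.

Let $U$ and $W$ be graphs as in the second condition. The probability that $(\gamma,\gamma')$ is a link with sides $U,W$ is exactly $\rho\,\P(K_a=U,K_b=W)$. Hence, for every function $F$,
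\begin{equation}\label{e:switch}
\E\sum_{\text{links}}\text{weight}\times F(\gamma,U,W)=\sum_{x,y}\sum_{\gamma:x\to y}Q(\gamma)\,\E\big[F(\gamma,K_a,K_b);\ ax|yb,\ \gamma\text{ good}\big].
\end{equation}
Let $Z_{ab}$ be the total weight of the links for $(a,b)$. It is a function of the cluster of $a$, as a graph, and it vanishes unless $a\conn b$. By \eqref{e:switch},
\begin{equation}\label{e:EZ}
\E Z_{ab}\le TQT(a,b).
\end{equation}

\emph{Step 3: subadditivity.} We claim that for every link $(\gamma,\gamma')$, with endpoints $x,y$ and sides $U,W$,
\begin{equation}\label{e:subadd}
Z_{ab}\le Z_{ax}(U)+Z_{yb}(W)+5nM\Lambda^3.
\end{equation}
For every link $(\gamma_1,\gamma_1')$, the path $\gamma_1'$ is part of the geodesic from $a$ to $b$. Suppose that it ends more than $\ell$ steps before $u$. By \eqref{e:good}, the endpoint $y_1$ of $\gamma_1$ lies in $U$, and $x$ lies beyond $\gamma_1'$. So $(\gamma_1,\gamma_1')$ is a link for $(a,x)$ in $U$. There its sides are smaller, so its weight is at least as large. In the same way, a link that starts more than $\ell$ steps after $v$ is counted in $Z_{yb}(W)$.

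At most $5\ell n$ choices of $\gamma_1'$ remain. Fix one, running from $u_1$ to $v_1$. By the Harris and BK inequalities, the geodesic from $x_1$ to $y_1$ contains $\gamma_1'$ with probability at most $T(x_1,u_1)\pi(\gamma_1')T(v_1,y_1)$. Sum over $x_1$ and $y_1$ in the two sides, and use \eqref{e:good} and $\rho\ge\pi(\gamma_1')$. The links with this $\gamma_1'$ have total weight at most $M\Lambda^2/n$. This proves \eqref{e:subadd}.

\smallskip
\emph{Step 4: conclusion.} For $C_0$ large, $5nM\Lambda^3\le\theta\chi$. Let $Z^\alpha_{ab}\le Z_{ab}$ be the weight of the links with $\alpha(a,x)\alpha(y,b)=1$. By \eqref{e:switch}, its mean is the contribution of the good paths to $J_\alpha(a,b)$. By \eqref{e:switch}, \eqref{e:EZ} and \eqref{e:subadd},
\[
\sum_b\E[Z^\alpha_{ab}Z_{ab}]\le2\chi\|\alpha\cdot(TQT)\|+\theta\chi^3 .
\]
Since $Z^\alpha_{ab}\le z\chi\one_{\{a\conn b\}}+Z^\alpha_{ab}Z_{ab}/(z\chi)$, the lemma follows.
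\end{proof}

Let $\mu=T/\chi$, a symmetric stochastic kernel.

\begin{lemma}\label{lem:absorb}
There is an absolute constant $C_1$ such that if $Q$ is $(n,M)$-short, $\theta\in(0,1)$ and $\chi\ge n(LM/\theta)^{C_1}$, then
\[
\big\|\big(\mu Q\mu-(L/\theta)^{C_1}\mu\big)_+\big\|\le\theta .
\]
\end{lemma}

\begin{proof}
For a set $K$ and $w\in K$, put $\psi_K(w,b)=\one_{\{w=b\}}+p\sum_{w'\sim w}T^K(w',b)$. Splitting a path at its last visit to $K$ gives
\[
T(y,b)-T^K(y,b)\le\sum_{w\in K}T(y,w)\psi_K(w,b).
\]
Since $\P(ax|yb)=\E[\one_{\{x\in K_a\}}T^{K_a}(y,b)]$, it follows that
\[
TQT(a,b)\le J_1(a,b)+\E\sum_{w\in K_a}Y_{QT}(w)\,\psi_{K_a}(w,b).
\]
We have $\sum_b\psi_K(w,b)\lesssim\chi$. So by Lemma~\ref{lem:Y}, the terms with $Y_{QT}(w)>\Lambda$ have mass $\lesssim\chi^2/\Lambda$. Opening the edge $ww'$ makes it pivotal, so the other terms contribute at most $\Lambda\,\E[1+d(a,b);\,a\conn b]$. By \eqref{e:tree}, this is at most $\Lambda^3\chi T(a,b)$ plus a kernel of mass $2\chi^2/\Lambda$. Take $\Lambda=L^C/\theta$ with $C$ large, and bound $J_1$ by Lemma~\ref{lem:surgery} with $z=\Lambda$ and with $\theta/4$ in place of $\theta$.
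\end{proof}

\subsection{Proof of Proposition \ref{prop:mix}}
Put
\[
\theta=\frac1{100L},\qquad z=(L/\theta)^{C_1},\qquad\zeta=z^2(Lz^2/\theta)^{C_1},\qquad M=\zeta^2/\theta,
\]
so that $M\lesssim1$. For $0\le k\le\log_2L$ we construct parameters $q_k$, numbers $n_k\le L^{Ck}$ with $\chi(q_k)\le2n_k$, and kernels $Q_k\le\nu_k$, such that
\begin{enumerate}
\item[(i)] $Q_k$ is $(n_k,M)$-short at $q_k$, and $1-\|Q_k\|\le4\theta(2^k-1)$;
\item[(ii)] $\nu_k$ is a product of stochastic kernels, $2^k$ of which are equal to $P$.
\end{enumerate}
Start with $q_0=1/(2m)$, $n_0=1$ and $Q_0=\nu_0=P$.

Given stage $k$, choose $q_{k+1}$ so that $\chi=2n_k(LMz^2/\theta)^{C_1}$. This is $V^{o(1)}$ by \eqref{e:hyp}, so $q_k\le q_{k+1}<p_c$. Working at $q_{k+1}$, put
\[
Q'=\min\{\mu Q_k\mu,\,z\mu\},\quad n_{k+1}=\frac{\zeta\chi}\theta,\quad Q_{k+1}=\min\Big\{(Q')^2,\,\frac\zeta\chi T_{n_{k+1}}\Big\},\quad\nu_{k+1}=(\mu\nu_k\mu)^2 .
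\]
Then $Q_{k+1}\le\nu_{k+1}$, and $Q_{k+1}$ is $(n_{k+1},M)$-short because $\zeta/\chi=M/n_{k+1}$. Lemma~\ref{lem:absorb} gives $\|Q'\|\ge\|Q_k\|-\theta$. Applied to the identity matrix with $\theta/z^2$ in place of $\theta$, it also gives $\|(z^2\mu^2-\zeta\mu)_+\|\le\theta$. By \eqref{e:tree}, replacing $\zeta\mu$ by $(\zeta/\chi)T_{n_{k+1}}$ loses mass at most $\theta$. Thus $1-\|Q_{k+1}\|\le2(1-\|Q_k\|)+4\theta$, and the induction is complete.

Let $Q,\nu,n$ be the output at $2^k=L$. By \eqref{e:hyp}, $n=V^{o(1)}$. A stochastic kernel is a contraction on the orthogonal complement of the constants. On that space $\nu$ therefore has norm at most $(1-1/\trel)^L\le1/(10V)$. Hence
\begin{equation}\label{e:Qflat}
Q\le\frac{1.1}V,\qquad\|Q\|\ge0.96,\qquad Q^2\ge\frac{1.1}V\big(2\|Q\|-1.1\big)\ge\frac{0.9}V ,
\end{equation}
where the last bound uses $st\ge c(s+t-c)$ for $s,t\le c$.

Let $\beta=L^{-C}$ for a large constant $C$, choose $p_1$ so that $\chi=2n(LM/\beta^2)^{C_0}$, and work at $p_1$. By \eqref{e:Qflat}, Harris' inequality and \eqref{e:max},
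\[
\frac{0.9}{M^2V}\le T^2(a,b)\le\E[|K_a|;\,a\conn b]\le\chi^2\log^2V\cdot T(a,b)+V^{-2}.
\]
This is the lower bound.

For the upper bound, let $\alpha$ be the indicator of $T\ge2\chi/(\beta^2V)$. As $TQT\le2\chi^2/V$, we have $\|\alpha\cdot(TQT)\|\le\beta^2\chi^2$. Lemma~\ref{lem:surgery} with $\theta=\beta^2$ and $z=\beta$ gives $\|J_\alpha\|\le5\beta\chi^2$. On the other hand $\P(ax|yb)\le T(a,x)T(y,b)$ for all four points, so \eqref{e:Abar} gives
\[
\|J_\alpha\|\ge\|Q\|\,\|\alpha\cdot T\|^2-\sum_yQ(o,y)\big(\chi^2-A(o,y)\big)\ge\tfrac12\|\alpha\cdot T\|^2-\frac{2\chi^5}V .
\]
Thus $\|\alpha\cdot T\|\le4\sqrt\beta\,\chi$. By Lemma~\ref{lem:apriori}(b), the factor $m(p_c-p_1)/(1-p_1)$ is $\lesssim1/\chi$. For $C$ large, its product $N$ with $\alpha\cdot T$ has mass at most $1/4$. Where $\alpha=0$ we have $T\le V^{-1+o(1)}$.\qed

\section{The scaling limit: proof of Theorem \ref{thm:limit}}\label{sec:limit}

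We assume \eqref{e:hyp} throughout this section, so that $L=V^{o(1)}$. For disjoint sets $K,K'$, let $c(K,K')$ be the number of edges between them divided by $m$. We use the standard monotone coupling of all parameters. Passing from $q$ to $p>q$ opens an edge between two $q$-clusters $K,K'$ with probability $1-e^{-tc(K,K')}$, independently for different pairs, where
\[
t=t(q,p):=m\log\frac{1-q}{1-p}.
\]

\subsection{Rough bounds on the number of edges between clusters}

\begin{lemma}\label{lem:contact}
Let $p\le p_c$ satisfy $\chi(p)\ge2\chi(p_1)$. Then wop all pairs of distinct clusters satisfy
\[
c(K,K')\le V^{o(1)}\Big(1+\frac{|K||K'|}V\Big)\qquad\text{and}\qquad\frac{|K||K'|}V\le V^{o(1)}\big(1+c(K,K')\big).
\]
The first bound also holds under $\P^S$, uniformly in $S$.
\end{lemma}

\begin{proof}
Condition on the cluster of a given vertex being $W$, and fix $x\notin W$. By a union bound it suffices to treat $K=K_x$ and $K'=W$. Put $\psi=D\one_W$, so that $c(K,W)=\psi(K)$.

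Explore $K$ as follows. First reveal the $p_1$-cluster of $x$. Then repeatedly test an edge from the discovered set $U$ to a vertex $v\notin U\cup W$. If it is $p$-open, add the $p_1$-cluster of $v$ to $U$. Each test succeeds with probability $s/m$, where $s=m(p-p_1)/(1-p_1)$. By \eqref{e:russo}, $s\ge1/(2\chi(p_1))$.

Fix $\phi:\Vcal\to[0,1]$. The $\phi$-mass added in one step has conditional mean $(s/m)\tau^{U\cup W}\phi(v)$. Let $\Sigma_\phi$ be the sum of these means. By \eqref{e:max}, truncating each step at $\chi(p_1)^2\log^2V$ has a negligible effect. So \eqref{e:mart} gives, wop,
\begin{equation}\label{e:twosided}
\tfrac12\Sigma_\phi-V^{o(1)}\le\phi(K)\le2\Sigma_\phi+V^{o(1)}.
\end{equation}

We have $\Sigma_\phi\le s(D\tau\phi)(K)$. Put $\phi'=4DN\phi$, which takes values in $[0,1]$ and satisfies $\phi'(\Vcal)\le\phi(\Vcal)$. By Proposition~\ref{prop:mix},
\[
\phi(K)\le\tfrac12\phi'(K)+V^{o(1)}\big(1+|K|\phi(\Vcal)/V\big).
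\]
Iterating $\lceil\log_2V\rceil$ times from $\phi=\psi$ proves the first bound. The argument is unchanged under $\P^S$.

Every edge from $K$ to $\Vcal\setminus(K\cup W)$ is tested, so $\Sigma_\psi\ge s\Sigma$, where $\Sigma=(D\tau^{K\cup W}\psi)(K)$. Now regard $K$ and $W$ as fixed sets. A path from one to the other contains a segment from $K$ to $W$ whose interior avoids both. The BK inequality gives
\[
\sum_{u\in K,\,w\in W}\tau(u,w)\le\chi(p_1)^2\big(mp_1\psi(K)+(mp_1)^2\Sigma\big).
\]
The left side is at least $|K||W|V^{-1-o(1)}$ by Proposition~\ref{prop:mix}. The right side is at most $V^{o(1)}(1+\psi(K))$ by \eqref{e:twosided}.
\end{proof}

\subsection{Discarding small clusters}
Given $q<p$ with $q\le p_c$, and a threshold $k$, define a graph $\Gcal(q,p,k)$. Its vertices are the $q$-clusters of size at least $k$, and two of them are adjacent if a $p$-open edge joins them. We identify its components with subsets of $\Vcal$. Let $\Xi(q,p,k)$ be the number of ordered pairs of vertices that are connected at $p$ but do not lie in a common component of $\Gcal(q,p,k)$.

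\begin{lemma}\label{lem:small}
$\E\,\Xi(q,p,k)\lesssim V\sqrt k\,\big(1+t(q,p)\chi(p)\big)^2$.
\end{lemma}

\begin{proof}
Contract the $q$-clusters. A self-avoiding $p$-open path joining a counted pair must visit a $q$-cluster $B$ with $|B|<k$. Condition on $B$ being a $q$-cluster. Each point of the pair either lies in $B$ or is connected in $G\setminus B$ to a $p$-open edge leaving $B$, and the two connections are disjoint. By the BK inequality, the expected number of such pairs is at most $|B|^2(1+t\chi(p))^2$. Sum over $B$ and use Lemma~\ref{lem:apriori}(c).
\end{proof}

\subsection{Sharp bounds on the number of edges between clusters}
Put $h=V^{1/10000}$ and $H=h^{100}$. Define $p_2<p_3<p_c$ and two thresholds by
\[
\chi(p_2)=\frac{V^{1/3}}H,\qquad k_2=\frac{V^{2/3}}{H^6},\qquad\chi(p_3)=\frac{V^{1/3}}h,\qquad k_3=\frac{V^{2/3}}{h^{10}}.
\]
Call a $p_3$-cluster \emph{big} if its size is at least $k_3$.

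\begin{lemma}\label{lem:mult}
There is a random variable $\kappa$ such that whp all pairs of distinct big clusters satisfy
\[
c(K,K')=(1\pm h^{-40})\,\kappa\,\frac{|K||K'|}V .
\]
\end{lemma}

\begin{proof}
Let $\Gcal=\Gcal(p_2,p_3,k_2)$ and $t=t(p_2,p_3)\lesssim HV^{-1/3}$. For a $p_3$-cluster $K$, let $K^*$ be the largest component of $\Gcal$ inside it, or $\emptyset$ if there is none. By Lemma~\ref{lem:small},
\[
\E\sum_K|K||K\setminus K^*|\le\E\,\Xi(p_2,p_3,k_2)\lesssim\frac{V^{4/3}}{Hh^2}.
\]
Conditioning on $K$ and $K^*$ shows that the mean of $\sum_{K\ne K'}|K||K'|\,c(K\setminus K^*,K')$ is at most $\chi(p_3)$ times this. By Markov's inequality, whp all distinct big $K,K'$ satisfy
\begin{equation}\label{e:leftover}
|K\setminus K^*|\le h^{-80}|K|,\qquad c(K\setminus K^*,K')\le h^{-60}|K||K'|/V.
\end{equation}
In view of this and \eqref{e:max}, it suffices to study the components $U$ of $\Gcal$ with $V^{2/3}/H\le|U|\le V^{2/3}$.

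Condition on the configuration at $p_2$. Let $s_i$ be the sizes of the vertices of $\Gcal$. Let $\mathsf C$ be the symmetric matrix with off-diagonal entries $c(i,j)$ and diagonal entries $s_i^2/V$. Since $k_2^2/V\ge V^{1/5}$, Lemma~\ref{lem:contact}, \eqref{e:max} and Markov's inequality show that whp, uniformly in $i$ and $j$,
\begin{equation}\label{e:rough}
\mathsf C_{ij}=V^{o(1)}\frac{s_is_j}V,\qquad\max_is_i\lesssim\frac{V^{2/3}}{H^2},\qquad\frac tV\sum_is_i^2\lesssim1 .
\end{equation}

Fix a vector $0\le f\le s$ and write $f(U)=\sum_{i\in U}f_i$. Explore the component $U$ of a given vertex of $\Gcal$ by testing pairs $(i,j)$ with $i$ discovered and $j$ undiscovered. Such a test adds $f$-mass with mean $(1-e^{-t\mathsf C_{ij}})f_j$, and $t\mathsf C_{ij}\le V^{o(1)}H^{-3}$. Every pair with $i\in U$ and $j\notin U$ is tested. For $U$ in our range of sizes, \eqref{e:rough} gives
\[
t(\mathsf Cf)(U)\le V^{o(1)}|U|,\qquad t\sum_{i,j\in U}\mathsf C_{ij}f_j\le V^{o(1)}\frac{|U|}H .
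\]
Hence \eqref{e:mart} with $\delta=H^{-1/2}$ shows that wop, for all such $U$,
\begin{equation}\label{e:eigen}
f(U)=t(\mathsf Cf)(U)\pm h^{-49}|U| .
\end{equation}
Below we use this for at most $V^2$ vectors $f$, all determined by the configuration at $p_2$.

Let $\varrho$ and $u$ be the Perron eigenvalue and eigenvector of $\mathsf C$. By \eqref{e:rough} we can normalize $u$ so that $V^{-o(1)}s\le u\le s$. If any $U$ in our range exists, then \eqref{e:eigen} with $f=u$ gives $t\varrho=1\pm V^{o(1)}h^{-49}$.

The stochastic matrix $\mathsf C_{ij}u_j/(\varrho u_i)$ has stationary distribution $u_j^2/\langle u,u\rangle$. By \eqref{e:rough}, each of its rows dominates $V^{-o(1)}$ times this distribution. Let $0\le f\le u$ and $f_r=(\mathsf C/\varrho)^rf$, so that $0\le f_r\le u$. By Doeblin's argument there is $R=V^{o(1)}$ such that
\[
f_R=\Big(\frac{\langle f,u\rangle}{\langle u,u\rangle}\pm\frac1V\Big)u .
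\]
Applying \eqref{e:eigen} to $f_0,\dots,f_{R-1}$ and telescoping, we get
\[
f(U)=\Big(\frac{\langle f,u\rangle}{\langle u,u\rangle}\pm h^{-48}\Big)u(U).
\]
We apply this to suitable multiples of $s$ and of the columns of $\mathsf C$. Each of these vectors is proportional to $u$ up to factors $V^{o(1)}$, so
\[
|U|=(1\pm h^{-47})\frac{\langle s,u\rangle}{\langle u,u\rangle}u(U),\qquad\sum_{i\in U}\mathsf C_{ij}=(1\pm h^{-47})\frac{\varrho u_j}{\langle u,u\rangle}u(U).
\]
Summing over $j$ in another such component $U'$ gives $c(U,U')=(1\pm h^{-46})\kappa|U||U'|/V$, where $\kappa=V\varrho\langle u,u\rangle/\langle s,u\rangle^2$. By \eqref{e:rough}, $\kappa=V^{o(1)}$. The lemma now follows from \eqref{e:leftover}.
\end{proof}

We next show that $\kappa$ is essentially deterministic. From now on $\chi=\chi(p_3)$, so that $\chi^3/V=h^{-3}$. At $p_3$, define
\[
\kappa_0=\frac1{\chi^2}\sum_yD(o,y)A(o,y),\qquad a=\Big(\frac{\chi^3}{\E|K_o|^2}\Big)^{1/3}.
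\]
We have $\kappa_0\approx1$ by Lemma~\ref{lem:apriori}(a) and \eqref{e:Abar}. By Lemma~\ref{lem:apriori}(c), half of $\chi$ comes from clusters of size $\gtrsim\chi^2$. Together with \eqref{e:tree} this gives $a\approx1$.

\begin{lemma}\label{lem:conc}
With high probability,
\[
\sum_{K\text{ big}}|K|^2=(1\pm h^{-1.4})V\chi,\qquad\sum_{K\text{ big}}|K|^3=(1+o(1))\frac{V\chi^3}{a^3},\qquad\kappa=(1\pm h^{-1.3})\kappa_0 .
\]
\end{lemma}

\begin{proof}
Let $\sigma_r=\sum_K|K|^r$, summed over all $p_3$-clusters. Conditioning on one cluster can only decrease the mean of the sum over the others. So $\Var\sigma_r\le\E\sigma_{2r}\lesssim V\chi^{4r-3}$ by \eqref{e:max}. For $r=2,3$ this is $\lesssim h^{-3}(\E\sigma_r)^2$. By Lemma~\ref{lem:apriori}(c), the clusters that are not big contribute a fraction $\lesssim h^{-4}$ of these means. This gives the first two claims.

Now let
\[
X=\sum_{K\ne K'}|K||K'|c(K,K')=\sum_{x\nconn y}c(K_x,K_y),
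\]
so that $\E X=\kappa_0V\chi^2$. By \eqref{e:max} and Lemma~\ref{lem:contact}, wop all clusters have size $\lesssim\chi^2$ and all pairs have $c(K,K')\le\chi$. The same holds under every $\P^S$. Condition on two clusters satisfying these bounds, and let $S$ be their union. The terms of $X$ that involve one of them have conditional mean $\lesssim\chi^5$. The other terms have conditional mean $\E^SX$. Removing $S$ from a configuration can increase the term indexed by $(x,y)$ only if it disconnects $x$ from $y$. So \eqref{e:through} gives $\E^SX\le\E X+|S|\chi^3+1$. Therefore
\[
\Var X\lesssim\chi^5\,\E X\lesssim h^{-3}(\E X)^2.
\]
Pairs that are not both big contribute $\lesssim V\chi\sqrt{k_3}\lesssim h^{-4}\E X$ to the mean. So whp the big pairs contribute $(1\pm h^{-1.4})\kappa_0V\chi^2$ to $X$.

By Lemma~\ref{lem:mult}, this contribution also equals
\[
(1\pm h^{-40})\frac\kappa V\Big(\Big(\sum_{K\text{ big}}|K|^2\Big)^2-\sum_{K\text{ big}}|K|^4\Big).
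\]
Since $\sigma_4\lesssim h^{-3}(V\chi)^2$ whp, the third claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}
Define $p_*$ and $b$ by
\[
t(p_3,p_*)=\frac1{\kappa_0\chi},\qquad b=\frac{1-p_*}{mp_*\kappa_0a^2}.
\]
By Lemma~\ref{lem:apriori}(b), $b\approx1$. Fix $\lambda$ and let $p=p_*(1+b\lambda V^{-1/3})$. Then
\begin{equation}\label{e:time}
t:=t(p_3,p)=\frac{a^2h+\lambda+o(1)}{\kappa_0a^2V^{1/3}}\lesssim hV^{-1/3}.
\end{equation}

Condition on the configuration at $p_3$, and give each big cluster $K$ the weight $x_K=|K|/(aV^{2/3})$. By Lemma~\ref{lem:conc} and \eqref{e:max}, whp
\[
\frac1{\sum x_K^2}=a^2h+o(1),\qquad\frac{\sum x_K^3}{(\sum x_K^2)^3}=1+o(1),\qquad\frac{\max x_K}{\sum x_K^2}\lesssim\frac1h .
\]
By \eqref{e:time} and Lemmas~\ref{lem:mult} and~\ref{lem:conc}, there are numbers $q^-\le q^+$, both equal to $a^2h+\lambda+o(1)$, such that whp
\[
q^-x_Kx_{K'}\le t\,c(K,K')\le q^+x_Kx_{K'}\qquad\text{for all big }K\ne K'.
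\]
We can therefore couple $\Gcal(p_3,p,k_3)$ between two of the random graphs of Lemma~\ref{lem:aldous}. The component weights of both converge to $\mathbf Z_\lambda$.

Suppose that one weighted graph is contained in another, and let $\mathbf x$ and $\mathbf x'$ be their decreasing sequences of component weights. The partial sums of $\mathbf x'$ dominate those of $\mathbf x$, so $\langle\mathbf x'-\mathbf x,\mathbf x\rangle\ge0$. Hence, as in \cite{Ald97},
\begin{equation}\label{e:l2}
\|\mathbf x'-\mathbf x\|_2^2\le\|\mathbf x'\|_2^2-\|\mathbf x\|_2^2 .
\end{equation}
For our two comparison graphs the squared norms are ordered and have the same limit law. Their difference thus tends to $0$ in probability. By \eqref{e:l2}, the component weights of $\Gcal(p_3,p,k_3)$ converge to $\mathbf Z_\lambda$ as well.

It remains to restore the clusters that are not big. Define $p_4$ by $\chi(p_4)=hV^{1/3}$. Lemma~\ref{lem:small} and \eqref{e:time} give
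\begin{equation}\label{e:Xifinal}
\E\,\Xi(p_3,p\wedge p_4,k_3)\lesssim V\cdot\frac{V^{1/3}}{h^5}\cdot h^4=\frac{V^{4/3}}h .
\end{equation}
Suppose that $p>p_4$ along a subsequence. Then $\Gcal(p_3,p_4,k_3)\subset\Gcal(p_3,p,k_3)$, so \eqref{e:Xifinal} shows that $|\Ccal_1|\lesssim V^{2/3}$ whp at $p_4$. Theorem~\ref{thm:exponents}(b) then gives $p_4/p_c-1\lesssim V^{-1/3}$. By \eqref{e:superupper}, $\chi(p_4)\lesssim V^{1/3}$, which is false.

So $p\le p_4$ for large $V$. By \eqref{e:l2} and \eqref{e:Xifinal}, the $\ell^2$ distance between $(aV^{2/3})^{-1}(|\Ccal_1|,|\Ccal_2|,\dots)$ and the component weights of $\Gcal(p_3,p,k_3)$ tends to $0$ in probability. This proves the theorem.\qed

\end{document}
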